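\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbf B}
\newcommand{\oB}{\mathbf U}
\newcommand{\bC}{\mathbf C}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bI}{\mathbf I}
\newcommand{\bR}{\mathbf R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\balpha}{\boldsymbol\alpha}
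\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\cA}{\mathscr A}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cR}{\mathscr R}
\newcommand{\cJ}{\mathcal L}
\newcommand{\curr}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\graph}{graph}

\title[Almgren's regularity theorem in Hilbert space]{Almgren's regularity theorem for mass minimizing rectifiable $G$ chains in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend F.J.\ Almgren's regularity theorem to infinite codimension: away from its boundary, an $m$ dimensional mass minimizing integral current in $\ell_2$ is a smooth submanifold outside a closed set of Hausdorff dimension at most $m-2$. For mass minimizing rectifiable $G$ chains we obtain the sharp bound $m-1$, provided the values of the norm of $G$ form a discrete closed set.
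\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a separable real Hilbert space, $(G,\|\cdot\|)$ is a complete normed Abelian group, and $m\ge2$. A member $T$ of the group $\cR_m(X;G)$ of rectifiable $G$ chains \cite{DH1} is a countably $m$ rectifiable set which carries, at almost every point, an orientation and a coefficient in $G$. Integrating the norm of the coefficient against $\cH^m$ gives a finite measure $\|T\|$, of total mass $\bM(T)$.

We call $T$ \emph{mass minimizing} in an open set $V\subset X\setminus\spt(\partial T)$ if each point of $V$ is the center of a ball such that $\bM(T)\le\bM(T+R)$ for all cycles $R\in\cR_m(X;G)$ supported in that ball. A point of $\spt(T)\cap V$ is \emph{regular} if $T$ agrees near that point with $g\curr M$, where $g\in G$ and $M$ is an oriented, embedded, $m$ dimensional $C^\infty$ submanifold of $X$. The other points of $\spt(T)\cap V$ form the relatively closed set $\Sing(T)$. We prove the following.

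\begin{Thm}\label{main}
Suppose that $\{\|g\|:g\in G\}$ is a discrete closed subset of $\R$, and let $T\in\cR_m(X;G)$ be mass minimizing in $V$. Then
\[
\dim_{\cH}\Sing(T)\le m-1\,.
\]
If $G=\Z$ with its usual norm, then
\[
\dim_{\cH}\Sing(T)\le m-2\,.
\]
\end{Thm}

Of the theory of chains we use only restriction, push-forward, slicing, the homotopy formula and the constancy theorem \cite{DH1,DH2}. The proof therefore applies word for word to the integral currents of L.\ Ambrosio and B.\ Kirchheim \cite{AK}, and in particular to the solutions of Plateau's problem in Hilbert space. We write $m_*=m-2$ if $G=\Z$ with its usual norm, and $m_*=m-1$ otherwise.

\begin{Cor}\label{sphere}
The bound $\dim_{\cH}\Sing(T)\le m_*$ also holds if $T$ is supported in the unit sphere of $X$ and its minimality is only tested against cycles supported in that sphere.
\end{Cor}

Being local, the corollary holds in every manifold locally isometric to a Hilbert sphere. Mass minimizing currents in such manifolds arise in A.\ Song's spherical Plateau problem \cite{So1,So2}. The closest earlier results are these.

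\begin{itemize}
\item \emph{Minimizers in finite dimension.} For $G=\Z$ and $\dim X<\infty$, Theorem~\ref{main} is due to F.J.\ Almgren \cite{Alm}. C.\ De Lellis and E.\ Spadaro \cite{DS} gave a shorter proof. The bound $m-1$ for $G=\Z/p\Z$ is due to C.\ De Lellis, J.\ Hirsch, A.\ Marchese and S.\ Stuvard \cite{DHMS}. B.\ White \cite{Wh} determined the coefficients $g$ for which closeness to a disk of multiplicity $g$ implies regularity.
\item \emph{Stationary varifolds in finite dimension.} C.\ Brena, C.\ De Lellis and F.\ Franceschini \cite{BDF} proved that stationary integral varifolds in $\R^n$ are $C^\infty$ rectifiable. Two recent preprints of OpenAI \cite{O1,O2} obtain their regularity almost everywhere, and then the bound $m-1$.
\item \emph{Minimizers in Hilbert space.} L.\ Ambrosio, C.\ De Lellis and T.\ Schmidt \cite{ADS} proved that the regular points of a mass minimizing integral current are dense in its support. T.\ De Pauw and R.\ Z\"ust \cite{DZ} proved dense $C^{1,\alpha}$ regularity for almost minimizing $G$ chains, under our hypothesis on $G$. They obtained regularity almost everywhere when all nonzero coefficients have the same norm. For $G=\Z$ these results leave open whether the singular set of a minimizer can have positive $\cH^m$ measure.
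\end{itemize}

Section~\ref{sec.examples} shows that both bounds are attained. Examples from \cite[Section 6]{DZ} show that one can neither drop the hypothesis on $G$ nor replace minimizing with almost minimizing.

The projection of a minimizer to a finite dimensional subspace need not minimize, so Theorem~\ref{main} does not follow from \cite{Alm} by approximation. The proofs in \cite{Alm,DS} do not carry over either, since they rely on compactness of multiple valued maps and their constants depend on the codimension. Our proof uses no result from that theory. Let $\bh(x,r)$ denote the error in the best uniform approximation of $\spt(T)\cap\B(x,r)$ by an almost flat minimal graph. There are four steps.

\begin{enumerate}
\item If $T$ lies within distance $h$ of a nearly minimal graph, then its excess over that graph is $O(h^2)$, and the part of the excess not seen by the linearized equations is $O(h^{2+\gamma})$ (Theorem~\ref{superlinear}).
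\item At a scale where $\bh$ is small but does not decay very fast, the points of highest density lie close to a set of dimension at most $m_*$ (Proposition~\ref{dimblowup} and Lemma~\ref{dichotomy}).
\item If $\bh(x,r)$ vanishes to infinite order as $r\to0$, then $x$ is regular (Theorem~\ref{ucp}).
\item A covering argument combines (2) and (3).
\end{enumerate}

In step (1) we must glue $T$ to a union of graphs at small cost. We do so with an explicit deformation which collapses, in each normal fiber, finitely many balls to points. Their radius is the distance between the two slices to be glued, and the two chains then have \emph{the same} image. This takes the place of Lipschitz approximation, of the isoperimetric inequality and of the regularity theory of multiple valued harmonic maps. In step (2) we never pass to the limit in the normalized height, which may tend weakly to zero. We keep only the scalar products of the height and its derivatives, which are measures on $\R^m$. In step (4) a ball receives the weight $r^s\bh(x,r)^\sigma$, with $s>m_*$ and $\sigma$ small. The total weight of a cover decreases under refinement whether $\bh$ decays fast or not. As a result a center manifold is needed only in step (3), where all errors are high powers of the scale.

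Several ideas are borrowed. The center manifold, the frequency function and stratification are Almgren's. So is the estimate (1) for integral currents in $\R^n$, and the route to it through higher integrability is that of \cite{DS}. Correcting a minimal graph by the average of the surface goes back to \cite{BDF}. Gluing such graphs after stopping where the height exceeds a high power of the scale, and recording a blow-up as a positive semidefinite array of measures, are done in \cite{O1,O2}; see also \cite{HiS}. Our weighted frequency and the volume corrected radial field of Lemma~\ref{hardtsimon} have counterparts there too. That lemma is a curved form of an inequality of R.\ Hardt and L.\ Simon \cite{HS}. Step (3) should be compared with the unique continuation theorem of C.\ Brena and S.\ Decio \cite{BD}.

\section{Preliminary results for chains close to a graph}

\subsection{Conventions and stationarity}
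Closed and open balls in a Hilbert space are $\B(x,r)$ and $\oB(x,r)$. In an $m$-plane we write $B(y,r)$ for open balls, $B_r=B(0,r)$, $|E|$ for Lebesgue measure, and $\balpha(m)=|B_1|$. We normalize the norm of $G$ so that $\|g\|\ge1$ for $g\ne0$. For a chain $T$ we put $\mu=\|T\|$. We let $S=S(x)$ be the orthogonal projection onto the approximate tangent plane, $S^\perp=I-S$, and $\dv_S\Xi=\tr(S\,D\Xi)$.

Suppose $T$ has no boundary in a ball and minimizes mass with respect to cycles supported there. Comparing $T$ with its images under $I+\epsilon\Xi$ gives
\begin{equation}\label{stationary}
\int\dv_S\Xi\,d\mu=0
\end{equation}
for all Lipschitz $C^1$ fields $\Xi$ supported in the ball. The classical consequences \cite[\S17]{Sim} are proved with radial fields and remain true in $X$. Thus the density $\Theta(a)$ of $\mu$ exists, $\Theta\ge1$ on $\spt(T)$, and
\begin{equation}\label{monotonicity}
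\frac{\mu(\B(a,r))}{\balpha(m)r^m}-\Theta(a)=\frac1{\balpha(m)}\int_{\B(a,r)}\frac{|S^\perp(x-a)|^2}{|x-a|^{m+2}}\,d\mu\,.
\end{equation}
Also, if $a\in\spt(T)$, $u\ge0$ and $\dv_S\nabla u\ge-b$ in $\B(a,r)$ for a constant $b\ge0$, then
\begin{equation}\label{meanvalue}
u(a)\le Cr^{-m}\int_{\B(a,r)}u\,d\mu+Cbr^2\,.
\end{equation}

Fix $\Theta_0$. We call $T$ \emph{admissible} if it is as above in $\B(0,30)$ and $\mu(\B(a,r))\le\Theta_0r^m$ for every ball in $\B(0,30)$. By \eqref{monotonicity}, all sufficiently large dilations of a minimizer about points near a given point are admissible, with one $\Theta_0$. Unless stated otherwise, positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $m$, $G$ and $\Theta_0$. The two density bounds show that $\cH^m\res\spt(T)\le C\mu$ in $\oB(0,30)$. They also show that an $\epsilon r$ separated subset of $\spt(T)\cap\B(a,r)\subset\B(0,10)$ has at most $C\epsilon^{-m}$ points, for $\epsilon\le1$. In particular the support is locally compact.

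\subsection{Minimal graphs in Hilbert space}

\begin{Lem}\label{elliptic}
Let $Z$ be a separable Hilbert space. The following hold with constants independent of $Z$.
\begin{enumerate}
\item Consider $a^{ij}\partial_{ij}+b^i\partial_i+c$ acting on $Z$ valued maps on a ball of $\R^m$. Assume the coefficients are smooth, the $a^{ij}$ are real and uniformly elliptic, and $b^i,c$ are bounded operators on $Z$. Then the usual interior regularity and estimates in the Sobolev spaces $H^j$ hold for $L^2$ solutions. If $b^i,c$ are small, the operator is an isomorphism $H^{j+2}\cap H^1_0\to H^j$.
\item If $f,f'\in C^3(B_1;Z)$ have minimal graphs and their first and second derivatives are bounded by $\kappa\le1$, then they are smooth. On each smaller ball, $\|Df\|_{C^j}\le C_j\kappa$ and $\|f-f'\|_{C^j}\le C_j\sup_{B_1}|f-f'|$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), apply the scalar estimates for $a^{ij}\partial_{ij}$ to the coordinates in an orthonormal basis, sum their squares, and treat the lower order terms as a right hand side. In (2), each $\langle f,e\rangle$ solves $g^{ij}\partial_{ij}u=0$, where $g_{ij}$ is the induced metric. Apply Schauder's estimates, take the supremum over $|e|=1$, and iterate. The difference $f-f'$ then solves an equation of type (1).
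\end{proof}

\subsection{Normal coordinates and excess}

\begin{Def}\label{pair}
Let $W$ be an oriented $m$-plane, $Z=W^\perp$, and let $\pi,\pi^\perp$ be the projections onto $W,Z$. We call $(T,M)$ an \emph{$(h,\kappa)$ pair} if
\begin{enumerate}
\item $T$ is admissible and $\spt(T)$ meets $\B(0,1/2)$;
\item $M$ is the graph of $f:B_{3/2}\to Z$ with $\|f\|_{C^5}\le\kappa$, and its mean curvature satisfies $|H|\le h$;
\item $\dist(x,M)\le h$ for all $x\in\spt(T)\cap\B(0,1)$.
\end{enumerate}
We always assume $0<h,\kappa\le\kappa_0$, where the constant $\kappa_0$ will be decreased finitely many times.
\end{Def}

Fix a pair and disregard the part of $T$ outside $\B(0,1)$. Put
\[
\varepsilon_M=h\sup|H|+\kappa^2h^2\le2h^2\,.
\]
We identify $M$ with $B_{3/2}$ through $\pi$ and write $\vol$ for its area measure. Let $\tau(y)$ be the projection onto $T_yM$, $A$ the second fundamental form, $A_\nu$ the shape operator, and $\nabla$ the tangential or normal connection. The polar decomposition of $\tau^\perp(y)|_Z$ gives isometries $R(y)$ of $Z$ onto the normal spaces, with $\|R-I\|_{C^1}\le C\kappa$. A point near $M$ is uniquely $x=y+f(y)+R(y)z$. We write
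\[
x=(y,z),\qquad p(x)=y,\qquad n(x)=R(y)z,\qquad d=|z|\,,
\]
and $\bC(E)=\{(y,z):y\in E,\ |z|<1/100\}$. Functions and fields on $M$ are tacitly composed with $p$, and are cut off in $z$ away from $\spt(T)$ when used in \eqref{stationary}. With $U=(I-A_n)^{-1}$ one has $Dp=U\tau$ and $Dn=I-U\tau$.

The tilt of $T$ is measured by $\sigma=\tau S^\perp\tau$ and $t^2=\tr\sigma$. For $Y$ tangent and $\nu$ normal to $M$ one has $|S^\perp Y|\le t|Y|$ and $|S\nu|\le t|\nu|$. The Jacobian of $p$ along $T$ is
\begin{equation}\label{jacp}
J=J_0\big(1+O(|H|d+\kappa^2d^2)\big),\qquad J_0=\sqrt{\det(I-\sigma)}\,,
\end{equation}
and $ct^2\le1-J_0=\frac12t^2+O(t^4)$. By the constancy theorem, $p_\#T=g_0\curr M$ over $B_{9/10}$ for some $g_0\in G$. We call $Q=\|g_0\|$ the \emph{multiplicity} of the pair. The area formula gives $p_\#(J\mu)=\vartheta\vol$, where $\vartheta(y)$ is the sum of the norms of the coefficients over $y$. By the triangle inequality $\vartheta\ge Q$, and in particular $Q\le C$. The \emph{excess measure} on $B_{9/10}$ is
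\[
\be=p_\#(t^2\mu)+(\vartheta-Q)\vol\ \ge0\,.
\]
From \eqref{jacp} we get
\begin{equation}\label{massexcess}
p_\#\mu-Q\vol=p_\#((1-J)\mu)+(\vartheta-Q)\vol\,,
\end{equation}
\begin{equation}\label{massexcess2}
c\,\be-C\varepsilon_M\vol\le p_\#\mu-Q\vol\le C\be+C\varepsilon_M\vol\,.
\end{equation}

We shall deform chains by maps $F(y,z)=(y,\zeta(y,z))$, where $|z|,|\zeta|\le Ch$ and $\Lip\zeta\le C$. Along a tangent plane $S$, the component of $DF$ tangent to $M$ is $(I-A_{R\zeta})U\tau$, whose Jacobian is at most $1+C\varepsilon_M$. The normal component is $O(|D^S\zeta|+\kappa h)$, where $D^S$ is the derivative along $S$. Hence
\begin{equation}\label{jacF}
J_SF\le1+C\varepsilon_M+C|D^S\zeta|^2\,,\qquad\text{and also}\qquad|D^Sz|\le C(t+\kappa h)\,.
\end{equation}
Similarly, if $a:E\to Z$ satisfies $|a|+\Lip a\le Ch$, its graph in normal coordinates has area
\begin{equation}\label{grapharea}
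\vol(E)+\tfrac12\int_E|Da|^2+O(\varepsilon_M+\kappa h^2+h^4)|E|\,.
\end{equation}

\subsection{First variations}
For a tangent field $Y$ on $M$ put $\hat Y=(I-A_n)Y$. For a normal field $N$ put $\hat N=N-\sum_i\langle n,\nabla_{e_i}N\rangle e_i$, where $(e_i)$ is an orthonormal tangent frame. The Jacobi operator is $\cJ N=\Delta N+\sum_{i,j}\langle A(e_i,e_j),N\rangle A(e_i,e_j)$.

\begin{Lem}\label{pointwise}
One has
\begin{align}
\dv_Sn&=t^2-\langle H,n\rangle+O(\kappa^2d^2+\kappa dt^2)\,,\label{divn}\\
\dv_S\hat Y&=\dv Y-\sigma:\nabla Y+O\big((|\nabla H|d+\kappa d^2+\kappa dt)|Y|+\kappa dt^2|\nabla Y|\big)\,,\label{divY}
\end{align}
and, if $M$ is minimal,
\begin{equation}\label{divN}
\dv_S\hat N=-\langle n,\cJ N\rangle+O\big((d^2+t^2)\|N\|_{C^2}\big)\,.
\end{equation}
\end{Lem}

\begin{proof}
Since $\dv_Sn=m-\tr((I-\sigma)U)$, \eqref{divn} follows. Next decompose $D\hat Y$ into blocks with respect to $\tau$ and $\tau^\perp$. The tangential block is $\xi\mapsto U^{-1}\nabla_{U\xi}Y-(\nabla_{U\xi}A)_nY$. By Codazzi's equation its trace is $\dv Y-\langle\nabla_YH,n\rangle+O(\kappa d^2|Y|)$, and it enters $\dv_S$ through its product with $I-\sigma$. The normal block vanishes. The mixed blocks are $\xi\mapsto A(U\xi,U^{-1}Y)$ and $\nu\mapsto-A_\nu Y$. Their sum is antisymmetric up to $O(\kappa d|Y|)$. Since $S$ is symmetric with mixed blocks $O(t)$, they contribute $O(\kappa dt|Y|)$. This proves \eqref{divY}.

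The tangential block of $D\hat N$ is $-(A_N+\langle n,\nabla^2N\rangle)U$. When $H=0$ its trace is $-\langle n,\cJ N\rangle+O(d^2\|N\|_{C^2})$. The normal block vanishes, and the mixed blocks are $\nabla N+O(d|\nabla N|)$ and $-(\nabla N)^*$. This proves \eqref{divN}.
\end{proof}

Define a scalar, a vector valued and a matrix valued measure on $B_{9/10}$, together with a remainder:
\begin{gather*}
\bw=p_\#(d^2\mu),\qquad\bv=p_\#(\tau Sn\,\mu),\qquad\bs=p_\#(\sigma\mu),\\
\br=p_\#\big((t^4+d(t^2+d^2+|H|+|\nabla H|))\mu\big)+(\vartheta-Q)\vol\,.
\end{gather*}
The array $\left(\begin{smallmatrix}\bs&\bv\\\bv^*&\bw\end{smallmatrix}\right)$ is positive semidefinite, because for $Y$ tangent and $a\in\R$
\begin{equation}\label{psd}
\sigma(Y,Y)+2a\langle\tau Sn,Y\rangle+a^2d^2=|S^\perp Y-an|^2\,.
\end{equation}

\begin{Lem}\label{identities}
For $C^1$ functions $\varphi$ and tangent fields $Y$ compactly supported in $B_{9/10}$,
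\begin{align}
\Big|\int\varphi\,d\tr\bs+\int\langle\nabla\varphi,d\bv\rangle\Big|&\le C\kappa\int|\varphi|\,d\bw+C\int(|\varphi|+|\nabla\varphi|)\,d\br\,,\label{outer}\\
\Big|\int\tfrac12\dv Y\,d\tr\bs-\int\nabla Y:d\bs\Big|&\le C\kappa\int|Y|\,d\tr\bs\notag\\
&\qquad+C\int(|Y|+|\nabla Y|)\,d(\kappa\bw+\br)\,,\label{inner}\\
\Big|\int\dv Y\,d\bw+2\int\langle Y,d\bv\rangle\Big|&\le C\int(|Y|+|\nabla Y|)\,d\br\,.\label{chain}
\end{align}
\end{Lem}

\begin{proof}
Test \eqref{stationary} with $\varphi n$, $\hat Y$ and $d^2\hat Y$, and use Lemma~\ref{pointwise} together with $\nabla(\varphi\circ p)=U\nabla\varphi$ and $\nabla d^2=2n$. For \eqref{inner}, subtract $Q\int\dv Y\,d\vol=0$ and expand \eqref{massexcess} by means of \eqref{jacp}.
\end{proof}

\begin{Lem}\label{basic}
One has $\be(B_{4/5})\le Ch^2$ and $g_0\neq0$. If $B(y,2s)\subset B_{4/5}$, then
\begin{equation}\label{supbound}
d^2\le Cs^{-m}\bw(B(y,2s))+C\varepsilon_M\qquad\text{on }\spt(T)\cap\bC(B(y,s))\,.
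\end{equation}
\end{Lem}

\begin{proof}
By \eqref{divn}, $\dv_Sn\ge\frac12t^2-C\varepsilon_M$. So \eqref{supbound} follows from \eqref{meanvalue}, and testing \eqref{stationary} with $\varphi^2n$ gives $\int_{\bC(B_{0.85})}t^2\,d\mu\le Ch^2$. Let $\eta=0$ on $B_{4/5}$ and $\eta=1$ off $B_{0.85}$. The image of $T$ under $(y,z)\mapsto(y,\eta(y)z)$ is a competitor which equals $g_0\curr M$ over $B_{4/5}$. By \eqref{jacF}, $\mu(\bC(B_{4/5}))\le Q\vol(B_{4/5})+Ch^2$. This bounds $\be$, by \eqref{massexcess2}. It also excludes $Q=0$, by the lower density bound.
\end{proof}

\section{Higher integrability of the excess}

In this section $(T,M)$ is an $(h,\kappa)$ pair.

\subsection{Slices}
Let $\bd(y)=\limsup_{\rho\to0}\be(B(y,\rho))/|B_\rho|$. This is the density of the absolutely continuous part of $\be$, and it is infinite almost everywhere for the singular part.

By rectifiability and the area formula, almost all of $B_{9/10}$ is partitioned into countably many measurable sets with the following property. Over each of them, $\spt(T)$ consists of finitely many disjoint graphs of Lipschitz maps $z_j$, carrying constant coefficients $g_j\ne0$ with $\sum g_j=g_0$. Orientations are lifted from $W$. Call $y$ \emph{ordinary} if it is a density point of its set, the $z_j$ are differentiable at $y$ with graphs tangent to $T$, and
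\begin{equation}\label{densitylower}
\bd(y)\ge c\Big(\vartheta(y)-Q+\sum_jt(y,z_j(y))^2\Big)\,.
\end{equation}
Almost every $y$ is ordinary, and we put $T_y=\sum g_j\curr{z_j(y)}$, a $0$ chain in $Z$. The tangent vector to the $j$th graph over $Y$ is $\hat Y+\nu$, with $\nu=R\,\partial_Yz_j+O(\kappa h|Y|)$ normal to $M$. Applying $\tau^\perp S^\perp$ to it we find, where $t\le1/2$,
\begin{equation}\label{slope}
R\,\partial_Yz_j=-\tau^\perp S^\perp Y+O\big((t^2+\kappa h)|Y|\big)\,.
\end{equation}
By the hypothesis on $G$, finite sums of norms take only finitely many values in a bounded interval. So $\vartheta>Q$ implies $\vartheta\ge Q+c$.

Let $\cA$ be the set of $0$ chains $\sum g_j\curr{z_j}$ in $Z$ with $g_j\ne0$, $\sum g_j=g_0$ and $\sum\|g_j\|=Q$. Such a sum has at most $Q$ terms, and no nonempty partial sum of the $g_j$ vanishes. For $P,P'\in\cA$ let $\cG(P,P')$ be the infimum of the length of the support of a polyhedral $1$ chain with boundary $P-P'$. This is a metric, and $\cG(\sum g_j\curr{z_j},\sum g_j\curr{z_j'})\le\sum|z_j-z_j'|$. Considering the connected components of such a support gives:
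\begin{itemize}
\item[$(*)$] If $\cG(P,P')<s$, then $\spt(P)\cup\spt(P')$ splits into classes of diameter less than $s$, on each of which $P$ and $P'$ have the same total coefficient. Each class meets both supports.
\end{itemize}

For a small constant $\epsilon_1$, let $\Gamma$ be the set of ordinary $y\in B_{3/5}$ such that $\be(B(y,\rho))\le\epsilon_1\rho^m$ for all $\rho\le1/10$. By \eqref{densitylower}, if $y\in\Gamma$ then $T_y\in\cA$ and $t\le1/2$ over $y$. Put
\[
\bt=\sqrt{\bd}+h\ \text{ on }\Gamma,\qquad\bt=1\ \text{ elsewhere}.
\]
By \eqref{densitylower} and \eqref{slope}, $|Dz_j|\le C\bt$ on $\Gamma$.

\begin{Lem}\label{cone}
If $\epsilon_1$ and $\kappa_0$ are small, the following hold for $y\in\Gamma$ and $y'\in B_{3/5}$.
\begin{enumerate}
\item If $(y',z')\in\spt(T)$, then $|z'-z_j(y)|\le|y-y'|$ for some $j$.
\item If $y'$ is ordinary and $s>|y-y'|$, then $T_y$ and $T_{y'}$ have the same total coefficient in each component of $\bigcup_j\oB(z_j(y),s)$.
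\item If $y'\in\Gamma$, then $\cG(T_y,T_{y'})\le4Q^2|y-y'|$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $s=|y-y'|$. We may assume $0<s<2h$. Let $e$ be the unit vector pointing from $x'=(y',z')$ to $x''=(y,z')$, so that $|S^\perp e|\le t+C\kappa$. Take a cutoff $\chi$ supported in $\B(0,s/4)$ and equal to $1$ on $\B(0,s/8)$, and put $\psi(u)=\int\chi(x-x'-ue)\,d\mu$. Then $\psi(0)\ge cs^m$. For $0\le u\le2s$, testing \eqref{stationary} with $\chi e$ gives
\[
|\psi'(u)|=\Big|\int\langle\nabla\chi,S^\perp e\rangle\,d\mu\Big|\le Cs^{m-1}(\sqrt{\epsilon_1}+\kappa)\,.
\]
Hence $\spt(T)$ meets $\B(x'',s/4)$, at a point $(y'',z'')$ with $|y''-y|\le s/2$ and $|z''-z'|\le s/2$. Iterate and pass to the limit.

(2) By (1), over the convex set $B(y,s)\cap B_{3/5}$ the components split $\spt(T)$ into relatively open and closed parts. Apply the constancy theorem to the projection of each part.

(3) The components in (2) have diameter at most $2Qs$. The two slices have at most $2Q$ points altogether. Join those lying in the same component by segments.
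\end{proof}

\begin{Lem}\label{poincare}
Put $q=2m/(m+1)$. Let $\Omega\subset\R^m$ be bounded, open and convex, $E\subset\Omega$ with $|E|\ge|\Omega|/2$, and let $u:E\to\cA$ be $L$-Lipschitz. Suppose $\phi\ge L$ on $\Omega\setminus E$, and $\phi$ bounds the approximate pointwise Lipschitz constant of $u$ almost everywhere on $E$. Then there is $y_0\in E$ such that every $L$-Lipschitz extension $\lambda$ of $\cG(u(\cdot),u(y_0))$ satisfies $\|\lambda\|_{L^2(\Omega)}\le C(\Omega)\|\phi\|_{L^q(\Omega)}$.
\end{Lem}

\begin{proof}
Let $I\phi(y)=\int_\Omega\phi(y')|y-y'|^{1-m}dy'$. Young's inequality gives $\|I\phi\|_2\le C\|\phi\|_q$. Choose $y_0\in E$ with $I\phi(y_0)\le C\|\phi\|_q$. Since $\lambda(y_0)=0$ and $|\nabla\lambda|\le\phi$ almost everywhere, $|\lambda(y)|\le C(I\phi(y)+I\phi(y_0))$.
\end{proof}

\subsection{A competitor obtained by collapsing}

\begin{Prop}\label{comparison}
Let $B'=B(y_1,r)$, and assume $B''=B(y_1,2r)\subset B_{3/5}$ meets $\Gamma$. Let $P=\sum_{i=1}^kg_i\curr{\graph a_i}$, where $a_i:B''\to Z$ satisfy $|a_i|+\Lip a_i\le Ch$, and $g_i\neq0$, $\sum g_i=g_0$, $\sum\|g_i\|=Q$. Put $P_y=\sum g_i\curr{a_i(y)}$, $L=5Q^2$ and
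\[
\lambda(y)=\inf\big\{\cG(T_{y'},P_{y'})+L|y-y'|:y'\in\Gamma\cap B''\big\}\,.
\]
If $\nu$ is a positive integer and $\lambda\le r/\nu$ on $B''$, then for some concentric ball $B$ with $B'\subset B\subset B''$,
\[
\mu(\bC(B))\le\|P\|(\bC(B))+\frac C\nu\Big(\be(B'')+\int_{B''}\bt^2\Big)+\frac{C\nu^2}{r^2}\int_{B''\setminus B'}\lambda^2+C\varepsilon_Mr^m\,.
\]
\end{Prop}

\begin{proof}
We may assume $\Lip a_i\le1$. By Lemma~\ref{cone}(3), $\lambda$ is an $L$-Lipschitz extension of $\cG(T_y,P_y)$ from $\Gamma\cap B''$. Hence $|\nabla\lambda|\le C\bt$ almost everywhere.

\emph{The collapsing map.} For $a\in Z$ and $\ell\ge0$ let $\psi_{a,\ell}(z)=z-\Pi_\ell(z-a)$, where $\Pi_\ell$ is the nearest point projection onto $\B(0,\ell)$. This map is $1$-Lipschitz in each of $z,a,\ell$. It moves $z$ toward $a$ and sends $\B(a,\ell)$ to $a$. Define
\[
\Psi^0=I,\qquad\Psi^i=\psi_{\Psi^{i-1}(a_i(y)),\ell}\circ\Psi^{i-1},\qquad\Psi_{y,\ell}=\Psi^k\,.
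\]
Since $\Psi^{i-1}$ is $1$-Lipschitz, $\Psi^i$ is constant on $\B(a_i(y),\ell)$. Thus $\Psi_{y,\ell}$ is constant on each of these $k$ balls. It is the identity when $\ell=0$, it preserves $\{|z|\le Ch\}$, and it is $C$-Lipschitz as a function of $(a_1(y),\dots,a_k(y),\ell,z)$.

We claim that if $\ell>\lambda(y)$, then $\Psi=\Psi_{y,\ell}$ maps the fiber of $\spt(T)$ over $y$ into the set of points $\Psi(a_i(y))$, and that
\begin{equation}\label{sameimage}
\Psi_\#T_y=\Psi_\#P_y\qquad\text{if $y$ is ordinary}.
\end{equation}
Choose $y'\in\Gamma\cap B''$, $s>|y-y'|$ and $s'>\cG(T_{y'},P_{y'})$ with $s'+2s<\ell$. Then $\Psi$ is constant on each $\B(a_i(y'),s'+s)$, so $\Psi_\#P_y=\Psi_\#P_{y'}$. By $(*)$, $\Psi_\#P_{y'}=\Psi_\#T_{y'}$, and each $\oB(z_j(y'),s)$ lies in one of those balls. The claim now follows from Lemma~\ref{cone}(1),(2).

\emph{The competitor.} Divide $B''\setminus B'$ into $\nu$ annuli of width $r/\nu$. Choose one, $\Omega$, carrying at most the fraction $1/\nu$ of the measure $\be+\bt^2dy$. Let $\partial B$ be its middle sphere. Take $0\le\eta\le1$ compactly supported in $\Omega$ and equal to $1$ near $\partial B$, with $|\nabla\eta|\le4\nu/r$. For $0<\delta<r/\nu$ put
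\[
\ell(y)=\eta(y)(\lambda(y)+\delta),\qquad F(y,z)=(y,\Psi_{y,\ell(y)}(z))\,,
\]
with $F$ the identity off $\bC(\Omega)$. Note that $\Lip\ell\le C$. By the claim, over a neighborhood of $\partial B$ the chains $F_\#T$ and $F_\#P$ are carried by the same $k$ Lipschitz graphs and have the same slices. So they coincide there. Consequently
\[
T'=F_\#(P\res\bC(B))+F_\#(T-T\res\bC(B))
\]
differs from $F_\#T$, and hence from $T$, by a cycle supported in $\B(0,1)$.

By \eqref{jacF}, over $\Omega$ the Jacobian of $F$ along $T$ is at most $1+C(\varepsilon_M+t^2+h^2+(\operatorname{lip}\ell)^2)$, where $\operatorname{lip}\ell\le C$ is the pointwise Lipschitz constant. The same bound without $t^2$ holds along $P$. Since $p_\#\mu\le C(\vol+\be)$, the inequality $\bM(T)\le\bM(T')$ gives
\[
\mu(\bC(B))\le\|P\|(\bC(B))+C\be(\Omega)+C\int_\Omega\Big(\varepsilon_M+\bt^2+\frac{\nu^2}{r^2}(\lambda+\delta)^2\Big)\,.
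\]
Let $\delta\to0$.
\end{proof}

\subsection{The superlinear estimate}

\begin{Thm}\label{superlinear}
There is a constant $0<\gamma\le1$ such that every $(h,\kappa)$ pair satisfies
\[
\int_{B_{1/2}}\min\{1,\bd\}\,d\be\le Ch^{2+\gamma}\,.
\]
Consequently $|B_{1/4}\setminus\Gamma|\le Ch^{2+\gamma}$ and $\br(B_{1/2})\le Ch^{2+\gamma}+Ch\sup(|H|+|\nabla H|)$.
\end{Thm}

\begin{proof}
We follow the scheme of Gehring's lemma \cite{Geh}. Large constants $\nu$, $C_1$, $C_2$ will be chosen in this order. Let $C_2h^2\le s\le1/C_2$, and let $y\in B_{0.55}$ with $\bd(y)>s$. Let $r$ be the largest radius up to $1/5$ with $\be(B(y,r))\ge s|B_r|$. By Lemma~\ref{basic}, $r\le C(h^2/s)^{1/m}\le1/100$. Put $B''=B(y,2r)$.

By the choice of $r$, an ordinary point of $B''$ can violate the condition defining $\Gamma$ only at radii below $r$. The maximal inequality gives $|B''\setminus\Gamma|\le C\be(B(y,3r))\le Csr^m$. Therefore
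\begin{equation}\label{tsquare}
\int_{B''}\bt^2\le Csr^m\,.
\end{equation}
Apply Lemma~\ref{poincare} to $y'\mapsto T_{y'}$ on $\Gamma\cap B''$. Let $P$ be the union of constant graphs with slice $T_{y_0}$. The function $\lambda$ of Proposition~\ref{comparison} satisfies
\[
r^{-m-2}\int_{B''}\lambda^2\le C\Big(r^{-m}\int_{B''}\bt^q\Big)^{2/q}\le Cs\,.
\]
Being $L$-Lipschitz, it is at most $Cs^{1/(m+2)}r\le r/\nu$. Proposition~\ref{comparison}, \eqref{massexcess2} and \eqref{grapharea} now give
\[
s\le\frac C\nu s+C\nu^2\Big(r^{-m}\int_{B''}\bt^q\Big)^{2/q}+Ch^2\,.
\]
If $\nu$ and $C_2$ are large, we conclude that $\int_{B''}\bt^q\ge cs^{q/2}r^m$. By \eqref{tsquare} and $q<2$, if $C_1$ is large the sets $\{\bt^2\le s/C_1\}$ and $\{\bt^2\ge C_1s\}$ contribute less than half of this lower bound. So $s/C_1<\bt^2<C_1s$ on a subset of $B''$ of measure at least $cr^m$. If $C_2$ is large, that subset lies in $\Gamma$ and in $E_s=\{s/(4C_1)<\bd\le C_1s\}$. Hence
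\[
\be(B(y,10r))\le Csr^m\le C\be(B''\cap E_s)\,.
\]

Put $\Phi(\rho,s)=\be(B_\rho\cap\{\bd>s\})$ and $\rho'=\rho+C(h^2/s)^{1/m}$. For $\rho\le0.55$, Vitali's covering lemma applied to the balls $B''$ yields
\[
\Phi(\rho,C_1s)\le C\be(B_{\rho'}\cap E_s)\le C\big(\Phi(\rho',s/(4C_1))-\Phi(\rho,C_1s)\big)\,.
\]
Thus $\Phi(\rho,C_1s)\le\frac C{C+1}\Phi(\rho',s/(4C_1))$. Iterate along $s_j=C_2h^2(4C_1^2)^j$. The total increase of the radius is at most $CC_2^{-1/m}\le0.05$. We obtain $\Phi(1/2,s)\le Ch^2(h^2/s)^{\gamma/2}$ for $0<s\le1$ and some $0<\gamma\le1$. Integrating in $s$ proves the first assertion.

The bound on $\br$ follows from \eqref{densitylower}, Lemma~\ref{basic} and the fact that $\vartheta>Q$ implies $\bd\ge c$. The bound on $|B_{1/4}\setminus\Gamma|$ is the maximal inequality for the restriction of $\be$ to $B_{1/2}\cap\{\bd>\epsilon_1/(2\balpha(m))\}$.
\end{proof}

\section{Blow-ups relative to minimal graphs}

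\subsection{Centering a minimal graph}
Fix $l=m+10$.

\begin{Lem}\label{centering}
Let $(T,M)$ be an $(h,\kappa)$ pair with $M$ minimal. There is $f':B_{1/2}\to Z$ with minimal graph $M'$ such that $\|f'-f\|_{C^6}\le Ch$ and the normal displacement $n'$ from $M'$ satisfies
\begin{equation}\label{centered}
\Big|\int\varphi(\pi x)\,n'(x)\,d\mu\Big|\le Ch^2\|\varphi\|_{C^l}
\end{equation}
for all real $\varphi\in C^\infty_c(B_{2/5})$.
\end{Lem}

\begin{proof}
In the trivialization $R$, the operator $\cJ$ is as in Lemma~\ref{elliptic}(1), with small lower order terms. Let $\cJ^{-1}$ solve the Dirichlet problem on $B_{9/10}$. Take $\chi\in C_c^\infty(B_{4/5})$ equal to $1$ on $B_{0.7}$. For a smooth normal field $\Phi$ supported in $B_{3/5}$ put
\[
\Lambda(\Phi)=-\int\langle n,[\cJ,\chi]\cJ^{-1}\Phi\rangle\,d\mu\,.
\]
Since $\cJ(\chi\cJ^{-1}\Phi)=\Phi+[\cJ,\chi]\cJ^{-1}\Phi$, \eqref{divN} and Lemma~\ref{basic} give
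\[
\int\langle n,\Phi\rangle\,d\mu=\Lambda(\Phi)+O(h^2\|\Phi\|_{H^l})\,.
\]
The field $\cJ^{-1}\Phi$ is a Jacobi field near $\spt(\nabla\chi)$, so interior estimates give $|\Lambda(\Phi)|\le Ch\|\Phi\|_{L^2}$. Thus $\Lambda(\Phi)=Q\int\langle N,\Phi\rangle\,d\vol$ for some $N$ with $\|N\|_{L^2(B_{3/5})}\le Ch$. Moreover $\Lambda(\cJ\Phi)=0$ for all $\Phi$ as above, so $\cJ N=0$ and $\|N\|_{H^{l+2}(B_{0.55})}\le Ch$. By \eqref{massexcess2}, for $\Phi$ supported in $B_{1/2}$,
\begin{equation}\label{centered0}
\int\langle n-N,\Phi\rangle\,d\mu=O(h^2\|\Phi\|_{H^l})\,.
\end{equation}

The mean curvature of the normal graph of a small field $N'$, projected to the normal bundle of $M$, is $\cJ N'+\mathcal Q(N')$. Here $\mathcal Q$ is a smooth function of the $2$-jet which vanishes to second order. Since $H^l$ is an algebra, the contraction principle gives $N_1\in H^{l+2}\cap H^1_0(B_{0.55})$, of norm $O(h^2)$, with $\cJ N_1=-\mathcal Q(N+N_1)$. The normal graph of $N+N_1$ is minimal and defines $f'$. Its normal spaces make an angle $O(h)$ with those of $M$, so $n'=n-N+O(h^2)$ on $\spt(T)$. Finally take $\Phi=\varphi\,\tau^\perp e$ in \eqref{centered0}, with $e\in X$ an arbitrary unit vector, and use $|\pi x-p(x)|\le h$.
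\end{proof}

\begin{Lem}\label{compatible}
Let $(T,M')$ and $(T,M'')$ be $(h,\kappa)$ pairs over the same plane. Assume both graphs are minimal and satisfy \eqref{centered} for $\varphi\in C_c^\infty(B_{4/5})$. Then $\|f'-f''\|_{C^6(B_{1/2})}\le Ch^{3/2}$.
\end{Lem}

\begin{proof}
As $g_0\ne0$, each point of $M'$ over $B_{9/10}$ is within $h$ of $\spt(T)$. So $|f'-f''|\le Ch$ there, and $\|f'-f''\|_{C^j(B_{4/5})}\le C_jh$ for all $j$ by Lemma~\ref{elliptic}. Put $\psi=\tau'^\perp(f''-f')$. On $\spt(T)$ one has $n'-n''=\psi\circ\pi+O(h^2)$. Hence \eqref{centered} and \eqref{massexcess2} give $|\int\varphi\psi\,d\vol|\le Ch^2\|\varphi\|_{C^l}$. Thus each $\langle\psi,e\rangle$, $|e|=1$, is $O(h^2)$ in a fixed negative norm and at most $C_jh$ in $C^j$. Interpolation with $j$ large gives $\|\psi\|_{C^6(B_{1/2})}\le Ch^{3/2}$. It remains to invert $\tau'^\perp|_Z$.
\end{proof}

\subsection{Points of high density}

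\begin{Lem}\label{hardtsimon}
Let $(T,M)$ be an $(h,\kappa)$ pair with $M$ minimal, and let $x_0\in\spt(T)\cap\B(0,1/4)$ satisfy $\Theta(x_0)\ge Q$. Then for $h\le s\le1/10$,
\[
\int_{\bC(B(p(x_0),s))}|n-n(x_0)|^2\,d\mu\le Ch^2s^{m+1}\,.
\]
\end{Lem}

\begin{proof}
In the domain of integration, $|n(x)-n(x_0)|\le\dist(x,M+n(x_0))+Chs$. Translating $M$ by $n(x_0)$ at most doubles $h$ and preserves the multiplicity. So we may assume $x_0\in M$.

Choose volume preserving coordinates $u$ on $M$ with $u(x_0)=0$, $Du(x_0)$ isometric and $|\nabla^2u|\le C\kappa$. To get them, replace $y^1$ by a primitive in $y^1$ of the area element and compose with an affine map. Let $Y=\sum u^i\partial/\partial u^i$. Then $\dv Y=m$, $\nabla Y=I+O(\kappa|u|)$ and $\frac12\nabla|u|^2=Y+O(\kappa|u|^2)$. Put
\[
\varrho^2=|u|^2+d^2,\qquad\Xi=\hat Y+n\,.
\]
Since $Dp\,\Xi=Y$, we have $\langle\Xi,\nabla d^2\rangle=2d^2$ and $\langle\Xi,\nabla\varrho\rangle=\varrho$. Also $\varrho\nabla\varrho=\Xi+E$, where $E$ is tangent to $M$ and $|E|\le C\kappa\varrho^2$; thus $|S^\perp E|\le C\kappa\varrho^2t$. By Lemma~\ref{pointwise}, $\dv_S\Xi=m+O(\kappa(\varrho t^2+d^2))$. Therefore
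\begin{align*}
\dv_S(\varrho^{-m}\Xi)&=\varrho^{-m}(\dv_S\Xi-m)+m\varrho^{-m-2}\langle S^\perp\Xi,\Xi+E\rangle\\
&\ge\varrho^{-m-2}|S^\perp\Xi|^2-C\kappa\varrho^{-m}(\varrho t^2+d^2)\,.
\end{align*}

Let $\varphi\in C_c^\infty(B_{4/5})$, with $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/2}$. Test \eqref{stationary} with $\varphi\chi(\varrho/\delta)\varrho^{-m}\Xi$, where $\chi$ vanishes near $0$ and increases to $1$ on $[0,1]$. Since $\Xi=x-x_0+O(\varrho^2)$, \eqref{monotonicity} shows that the term containing $\chi'$ tends to $m\balpha(m)\Theta(x_0)$ as $\delta\to0$. In the term containing $\nabla\varphi$ the integrand is
\[
\varrho^{-m}\langle S\Xi,U\nabla\varphi\rangle=|u|^{-m}\langle Y,\nabla\varphi\rangle+O(t^2+d^2)\,.
\]
By \eqref{massexcess2} and Lemma~\ref{basic}, its integral is $-m\balpha(m)Q+O(h^2)$. Put
\[
I_1=\int\frac{\varphi|S^\perp\Xi|^2}{\varrho^{m+2}}\,d\mu,\qquad I_2=\int\frac{\varphi d^2}{\varrho^{m+1}}\,d\mu,\qquad I_3=\int\frac{\varphi t^2}{\varrho^{m-1}}\,d\mu\,.
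\]
The last two are finite because $d\le\varrho$ and $t^2\le m$. As $\Theta(x_0)\ge Q$, we have shown $I_1\le Ch^2+C\kappa(I_2+I_3)$. Next,
\begin{align*}
\dv_S(d^2\varrho^{-m-1}\Xi)&\ge\varrho^{-m-1}\big(\tfrac12d^2-Cd|S^\perp\Xi|\big)\,,\\
\dv_S(\varrho^{1-m}n)&\ge\varrho^{1-m}\big(\tfrac12t^2-Cd^2-Cdt/\varrho\big)\,.
\end{align*}
Both fields are $O(\varrho^{2-m})$, so their products with $\varphi$ may be used in \eqref{stationary}. This gives $I_2\le Ch^2+CI_1$ and $I_3\le Ch^2+CI_2$. For $\kappa_0$ small we conclude that $I_2\le Ch^2$, which implies the lemma.
\end{proof}

\subsection{Frequency}
An \emph{exact triple} on an open subset of $\R^m$ consists of Radon measures $(\bw,\bv,\bs)$ which form a positive semidefinite array and for which the left sides of \eqref{outer}, \eqref{inner}, \eqref{chain} vanish, in the Euclidean metric.

Consider either an exact triple or the measures of a pair. Let $\varrho$ be the distance from a point $y$, in $\R^m$ or within $M$ respectively. With $Y=\varrho\nabla\varrho$ and $\phi=(r^2-\varrho^2)_+$, define functions of $(y,r)$:
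\[
\bH=\int\phi^2d\bw,\quad\bD=\int\phi^3d\tr\bs,\quad\bI=\int\phi^2\langle Y,d\bv\rangle,\quad\bR=\int\phi^2d\bs(Y,Y)\,,
\]
and $\bN=\bD/(6\bH)$. Positivity of the array gives $\bI^2\le\bH\bR$.

\begin{Lem}\label{frequency}
\begin{enumerate}
\item For an exact triple on a connected open set, either $\bw=0$ or $\bw$ is positive on every ball. In the second case
\[
r\bH'/\bH=m+4+2\bN,\qquad r\bN'=2(\bH\bR-\bI^2)/\bH^2\ge0\,.
\]
If $\bN(y,\cdot)\equiv\alpha$, then $\bR-2\alpha\bI+\alpha^2\bH\equiv0$.
\item For a pair, suppose that $\br(\{\varrho<r\})\le C\int(r-\varrho)_+^2\,d\bw$ for all small $r$, and that $\bH(y,r)=O(r^j)$ for every $j$. Then $\bw=0$ near $y$.
\end{enumerate}
\end{Lem}

\begin{proof}
One has $|Y|=\varrho$ and $\nabla Y=I+O(\varrho^2)$. In case (2), $\br(\{\varrho<r\})\le Cr^{-2}\bH$. Use $\phi^2Y$ in \eqref{chain}, $\phi^3$ in \eqref{outer} and $\phi^3Y$ in \eqref{inner}. Writing $\varrho^2=r^2-\phi$, we get
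\begin{align*}
r\bH'&=(m+4)\bH+2\bI+O(r\bH)\,,\\
\bD&=6\bI+O(r\bH)\,,\\
r\bD'&=(m+4)\bD+12\bR+O(r(\bH+\bD))\,,
\end{align*}
with no error terms in case (1). Where $\bH>0$ it follows that
\[
r\bN'=2(\bH\bR-\bI^2)/\bH^2+O(r(1+\bN))\,.
\]
Hence $e^{Cr}(1+\bN)$ is nondecreasing. If $\bH(y,r_0)>0$, then $r\bH'/\bH$ stays bounded as $r$ decreases from $r_0$, and $\bH(y,r)$ is bounded below by a positive multiple of a power of $r$. This proves (2). In case (1) it shows that if $\bw$ vanishes near $y$, then it vanishes on every ball about $y$ in the domain, and so everywhere. If $\bN\equiv\alpha$, then $\bI=\alpha\bH$ and $\bH\bR=\bI^2$, which gives the last assertion of (1).
\end{proof}

\subsection{Blow-up sequences}

\begin{Def}
A \emph{blow-up sequence} is a sequence of $(h_k,\kappa_k)$ pairs of the same multiplicity $Q$, with $h_k,\kappa_k\to0$ and $\sup(|H_k|+|\nabla H_k|)=o(h_k)$. We identify the base planes with $\R^m$. We also require that $h_k^{-2}(\bw_k,\bv_k,\bs_k)$ converge weakly on $B_{1/2}$ to a \emph{limit} $(\bw,\bv,\bs)$; by Lemma~\ref{basic} this holds for a subsequence. The sequence is \emph{centered} if the $M_k$ are minimal and $|\int\varphi\,n\,d\mu_k|=o(h_k)$ for each $\varphi\in C_c(B_{1/2})$.
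\end{Def}

Since $|n|\le h_k$, the last condition need only be checked for a dense set of $\varphi$. By Theorem~\ref{superlinear}, $\br_k(B_{1/2})=o(h_k^2)$. So the limit is an exact triple, by Lemma~\ref{identities}. Moreover \eqref{massexcess} and \eqref{supbound} give
\begin{gather}
h_k^{-2}(p_\#\mu_k-Q\vol)\rightharpoonup\tfrac12\tr\bs\,,\label{limitmass}\\
\limsup_k\ h_k^{-2}\sup_{\spt(T_k)\cap\bC(B(y,s))}d^2\le Cs^{-m}\bw(B(y,3s))\quad\text{if }B(y,3s)\subset B_{1/2}\,.\label{limitsup}
\end{gather}

\begin{Lem}\label{nobook}
If $G=\Z$, no centered blow-up sequence has a limit of the form
\begin{equation}\label{book}
(\bw,\bv,\bs)=c_0\big((y^1)^2,\ y^1e_1,\ e_1\otimes e_1\big)\,dy,\qquad c_0>0\,.
\end{equation}
\end{Lem}

\begin{proof}
Suppose otherwise and omit the index $k$. We may assume $g_0=Q$. The elements of $\cA$ are then sums of $Q$ points. By $(*)$, $\cG$ is comparable to the distance given by the best matching. For $y\in\Gamma$ write $T_y=\sum_{j=1}^Q\curr{z_j(y)}$. By \eqref{book}, \eqref{psd}, \eqref{slope} and Theorem~\ref{superlinear},
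\[
\int_{\Gamma\cap B_{1/4}}\sum_j\Big(|y^1\partial_1z_j-z_j|^2+\sum_{i\ge2}|\partial_iz_j|^2\Big)+|B_{1/4}\setminus\Gamma|=o(h^2)\,.
\]
Apply Lemma~\ref{poincare} to $y\mapsto\sum\curr{z_j(y)/y^1}$ on each of the sets $B_{1/4}\cap\{\pm y^1>\delta\}$. We obtain vectors $b_j^\pm\in Z$ such that the maps $a_j(y)=y^1b^\pm_j$, for $\pm y^1\ge0$, satisfy
\begin{equation}\label{closetobook}
\int\cG\Big(T_y,\sum_j\curr{a_j(y)}\Big)^2dy=o(h^2)\,,
\end{equation}
the integral being over $\Gamma\cap B_{1/4}\cap\{|y^1|>\delta\}$. As $|z_j|\le h$, this forces $|b_j^\pm|\le Ch$ for large $k$. So the remaining strip contributes $O(\delta h^2)$. Letting $\delta\to0$ slowly, we get \eqref{closetobook} over $\Gamma\cap B_{1/4}$. Comparing first and second moments on each half ball then gives
\[
\sum_jb^\pm_j=o(h),\qquad\sum_j|b_j^\pm|^2=(c_0+o(1))h^2\,.
\]
Some $b_i^+$ has length comparable to $h$, and $\sum_j(b_i^+-b_j^-)=Qb_i^++o(h)$. After relabeling, $b=b_1^+-b_1^-$ therefore satisfies $|b|\ge c_1h$, with $c_1>0$ independent of $k$.

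Take $\chi\in C_c^\infty(B_{1/8})$ with $\chi\ge0$ and $\chi(0)>0$. Replacing $a_1$ by $a_1+\epsilon\chi b$ changes its Dirichlet energy by
\[
|b|^2\Big(-2\epsilon\int_{\{y^1=0\}}\chi+\epsilon^2\int|\nabla\chi|^2\Big)\le-2c_2h^2\,,
\]
for suitable fixed $\epsilon,c_2>0$. Let $P$ be the sum of the graphs after this change. By \eqref{grapharea} and \eqref{limitmass}, uniformly for $1/8\le\rho\le1/4$,
\begin{align*}
\|P\|(\bC(B_\rho))&\le Q\vol(B_\rho)+\big(\tfrac12c_0|B_\rho|-c_2+o(1)\big)h^2\,,\\
\mu(\bC(B_\rho))&=Q\vol(B_\rho)+\big(\tfrac12c_0|B_\rho|+o(1)\big)h^2\,.
\end{align*}
Apply Proposition~\ref{comparison} with $B'=B_{1/8}$ and $\nu$ fixed. Here $\lambda\le Ch+L\dist(\cdot,\Gamma\cap B_{1/4})$ tends to $0$ uniformly. Also $\int_{B_{1/4}}\bt^2\le Ch^2$, and $\int_{B_{1/4}\setminus B_{1/8}}\lambda^2=o(h^2)$ by \eqref{closetobook}. We get $c_2\le C/\nu$, which is false for large $\nu$.
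\end{proof}

\begin{Prop}\label{dimblowup}
Consider a centered blow-up sequence with $\bw\ne0$. Let $\Delta$ be the compact set of all limit points of sequences $p(x_k)$, where $x_k\in\spt(T_k)\cap\B(0,1/4)$ has density at least $Q$ and $k$ runs through a subsequence. Then $\dim_{\cH}\Delta\le m_*$.
\end{Prop}

\begin{proof}
Let $p(x_k)\to y\in\Delta$. Take a cutoff $\varphi$ for $B(y,s)$ in the centering condition. With Lemma~\ref{hardtsimon} we get $|n(x_k)|\le Ch_ks^{1/2}+o(h_k)$. The same lemma then gives $\bw(B(y,s))\le Cs^{m+1}$. By Lemma~\ref{frequency}(1), $\alpha(y):=\bN(y,0+)\ge1/2$.

Suppose $\dim_{\cH}\Delta>s>m_*$. Then there are $y_0\in\Delta$, $r_i\to0$ and $y_i^1,\dots,y_i^{m_*+1}\in\Delta$ such that $\alpha(y_i^j)\to\alpha:=\alpha(y_0)$ and the points $(y^j_i-y_0)/r_i$ converge to linearly independent vectors $\xi^j$. Indeed, suppose not. Then for every $y_0\in\Delta$ and $\epsilon>0$ there is $\delta>0$ such that, for $r<\delta$, the points $y\in\Delta\cap B(y_0,r)$ with $|\alpha(y)-\alpha(y_0)|<\delta$ lie within $\epsilon r$ of an $m_*$-plane. So $\Delta$ is a countable union of sets which have this approximation property at all their points and all small scales. If $\epsilon$ is small in terms of $s$, iterated covering shows that such sets are $\cH^s$ null.

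Dilate the triple about $y_0$ by $1/r_i$ and normalize it by $\bH(0,1)=1$. By Lemma~\ref{frequency}(1) a subsequence converges to an exact triple on $\R^m$, denoted by the same letters. It satisfies $\bN(0,\cdot)\equiv\alpha$ and $\bN(\xi^j,\cdot)\ge\alpha$. Since $\bH(\xi^j,r)=O(r^{m+4+2\alpha})$ as $r\to\infty$, monotonicity forces $\bN(\xi^j,\cdot)\equiv\alpha$. By the last assertion of Lemma~\ref{frequency}(1), the vectors $(y,-\alpha)$ and $(y-\xi^j,-\alpha)$ lie in the kernel of the array at almost every $y$. Hence
\[
\bs\,\xi^j=0,\qquad\bs\,y=\alpha\bv,\qquad\langle\bv,y\rangle=\alpha\bw\,.
\]
If $m_*=m-1$, then $\bs=0$, contradicting $\alpha\ge1/2$.

Let $G=\Z$. After a rotation, $\bs=\varsigma\,e_1\otimes e_1$ for a nonzero measure $\varsigma$. By \eqref{inner}, $\varsigma$ is a constant multiple of Lebesgue measure. By \eqref{outer}, $\alpha=1$. So the triple has the form \eqref{book}.

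It remains to realize this triple by a centered blow-up sequence. With $\bw$ the original limit, put $\beta_i^2=r_i^{-m-2}\bw(B(y_0,6r_i))$. Dilate $(T_k,M_k)$ by $1/r_i$ about the point of $M_k$ over $y_0$. By \eqref{limitsup}, for fixed $i$ and large $k$ this gives a centered blow-up sequence with heights $C\beta_ih_k$. Its limit is a multiple of the $i$th dilated triple. The factor is bounded above and below independently of $i$, because $\bN(y_0,\cdot)$ is bounded. A diagonal sequence contradicts Lemma~\ref{nobook}.
\end{proof}

\section{Unique continuation}

A \emph{$\kappa$ disk at $(x,r)$} is a minimal submanifold $x+\graph f$, where $f:B_{2r}\subset W\to W^\perp$ for some $m$-plane $W$, $Df(0)=0$ and $|D^2f|\le\kappa/r$. For $x\in\spt(T)$ put
\[
\bh_\kappa(x,r)=\inf_M\ \sup\{\dist(x',M):x'\in\spt(T)\cap\B(x,r)\}\,,
\]
the infimum being over the $\kappa$ disks at $(x,r)$. This quantity does not decrease when $\kappa$ decreases. We take $\kappa\le\kappa_1$, where $\kappa_1$ is a small constant multiple of $\kappa_0$. By Lemma~\ref{elliptic}, a disk for which the supremum is at most $hr$, with $h$ small, yields after dilation an $(h,C\kappa+Ch)$ pair.

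Suppose $M$ is the translate by $x$ of a minimal graph over $B_{r/2}$ with $|Df|+r|D^2f|\le5\kappa$. If $x'\in\spt(T)\cap\B(x,r/100)$ and $r'\le r/100$, then
\begin{equation}\label{restrict}
\bh_\kappa(x',r')\le\sup\{\dist(x'',M):x''\in\spt(T)\cap\B(x',r')\}\,.
\end{equation}
This is trivial if the right side is at least $r'$. Otherwise, write $M$ as a graph over its tangent plane at the point nearest to $x'$. In particular, for such $x',r'$,
\begin{equation}\label{hmonotone}
\bh_\kappa(x',r')\le\bh_\kappa(x,r)\,.
\end{equation}

\begin{Thm}\label{ucp}
Let $T$ be admissible and $0\in\spt(T)$. If $\bh_{\kappa_1}(0,r)=O(r^j)$ as $r\to0$ for every $j$, then $0$ is a regular point.
\end{Thm}

\begin{proof}
We write $O(r^\infty)$ for a quantity which is $O(r^j)$ for every $j$, with constants depending on $T$.

\emph{Step 1: a common base plane.} For small dyadic $r$ choose a disk $M_r$ at $(0,r)$, with base plane $W_r$, whose error is $O(r^\infty)$. The multiplicity is nonzero by Lemma~\ref{basic}. So $M_{r/2}\cap\B(0,r/4)$ lies within $O(r^\infty)$ of $\spt(T)$, and hence of $M_r$. Both disks obey scale invariant bounds on all derivatives. By interpolation they differ in $\B(0,r/5)$ by $O(r^\infty)$ in $C^6$. Summing over $r$, we find that the $W_r$ converge to a plane $W$, to which $\spt(T)$ is tangent at $0$. Over $B_{r/10}\subset W$ the $M_r$ are graphs with uniformly bounded $C^6$ norms.

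Dilate $T$ by a large factor and consider only its part in $\B(0,1)$. We now have, for each $r\le1$, a minimal graph $f_r:B_r\to Z$ with $\|f_r\|_{C^6}\le\kappa_1/4$ and
\begin{equation}\label{infiniteorder}
|\pi^\perp x-f_r(\pi x)|=O(r^\infty)\qquad\text{for }x\in\spt(T),\ |\pi x|<r\,.
\end{equation}
Also $\pi(\spt(T))\supset B_{1/2}$.

\emph{Step 2: stopping scales.} Fix $K\ge13$ with $(K-1)(2+\gamma)\ge2K+2$, and put $\rho_k=10^{-4k}$. Call $y\in W$ \emph{good at level $k$} if there is a minimal graph $f$ over $B(y,\rho_{k-1})$ with $|Df|+|D^2f|\le\kappa_1$ and
\[
|\pi^\perp x-f(\pi x)|\le\rho_k^K\qquad\text{for }x\in\spt(T),\ \pi x\in B(y,\rho_{k-1})\,.
\]
By \eqref{infiniteorder}, for each $j$ all points of $B(0,\rho_k^{1/j})$ are good at level $k$ once $k$ is large. Fix a large $k_0$ and put $E_{k_0}=B(0,\rho_{k_0})$. For $k>k_0$ let $E_k$ consist of the points of $E_{k-1}$ which are good at level $k$. Then
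\begin{equation}\label{Ek}
B(0,\rho_k^{1/j})\subset E_k\qquad\text{for each $j$ and all large $k$}.
\end{equation}
Put $s(y)=\rho_k$ on $E_k\setminus E_{k+1}$, and $s=0$ on $\bigcap E_k$. By \eqref{Ek}, $s(y)=O(|y|^\infty)$.

\emph{Step 3: the center manifold.} For $y\in E_k$ apply Lemma~\ref{centering} at scale $\rho_{k-1}/2$, with $h=C\rho_k^{K-1}$. This gives a minimal graph $f_{y,k}$ over $B(y,2500\rho_k)$, within $C\rho_k^K$ of the support. Lemma~\ref{compatible} at scale $200\rho_k$ yields
\begin{equation}\label{neighbors}
|D^j(f_{y,k}-f_{y',k'})|\le C\rho_k^{1-j+3(K-1)/2}\le C\rho_k^{K+6-j}\quad\text{on }B(y,100\rho_k)
\end{equation}
for $j\le6$, if either $k'=k$, $y'\in E_k$ and $|y-y'|\le100\rho_k$, or $k'=k-1\ge k_0$ and $y'=y$.

Let $F_{k_0}=f_{0,k_0}$ on $B(0,100\rho_{k_0})$, where we take for $f_{0,k_0}$ the correction of $f_{\rho_{k_0-1}}$. For $k>k_0$ choose a maximal $\rho_k$ separated set $\{y_i\}\subset E_k$. Choose $\chi_i\in C^\infty_c(B(y_i,50\rho_k))$ with $|D^j\chi_i|\le C\rho_k^{-j}$ and $\sum\chi_i=1$ within distance $40\rho_k$ of $E_k$. Define
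\[
F_k=F_{k-1}+\sum_i\chi_i\,(f_{y_i,k}-F_{k-1})\,.
\]
For $y\in E_k$ one has $F_k=\sum\chi_if_{y_i,k}$ on $B(y,40\rho_k)$. So $F_k-f_{y,k}$ obeys the bound \eqref{neighbors} there; this is also true for $k=k_0$. Using this at level $k-1$, we find $|D^j(F_k-F_{k-1})|\le C\rho_k^{K+6-j}$ everywhere. Hence $F_k\to F$ in $C^6$, and
\begin{equation}\label{center}
|D^j(F-f_{y,k})|\le C\rho_k^{K+6-j}\qquad\text{on }B(y,40\rho_k),\quad y\in E_k,\quad j\le6\,.
\end{equation}
If $k_0$ is large, $\|F\|_{C^6}\le\kappa_1/3$. Since $0\in\bigcap E_k$, we have $F(0)=0$ and $DF(0)=0$. Let $M=\graph F$. For $y\in E_k$, \eqref{center} gives
\begin{equation}\label{centerbounds}
d\le C\rho_k^K\ \text{ on }\spt(T),\qquad|H|+|\nabla H|\le C\rho_k^{K+3}\qquad\text{over }B(y,20\rho_k)\,.
\end{equation}
So dilating $(T,M)$ by $1/(10\rho_k)$ about $y+F(y)$ produces a pair with $h=C\rho_k^{K-1}$. The case $y=0$, $k=k_0$ defines $\bw,\bv,\bs,\br$ near $0$. We express these measures in the undilated units, which only affects constants.

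\emph{Step 4: the remainder is controlled by the height.} Theorem~\ref{superlinear}, \eqref{centerbounds} and the choice of $K$ give
\begin{equation}\label{upperr}
\br(B(y,5\rho_k))\le C\rho_k^{m+2K+2}\qquad\text{for }y\in E_k\,.
\end{equation}
In particular $\br(\{s=0\})=0$. We claim that, for $y$ near $0$ with $s=s(y)>0$,
\begin{equation}\label{lowerw}
\bw(B)\ge cs^{m+2K}\qquad\text{for every ball $B\subset B(y,s)$ of radius }s/10\,.
\end{equation}
Let $s=\rho_k$. By \eqref{center}, $f_{y,k}$ satisfies on $B(y,\rho_k)$ the derivative bound in the definition of a good point. Since $y$ is not good at level $k+1$, some point of the support over $B(y,\rho_k)$ has vertical distance more than $\rho_{k+1}^K$ from this graph. By \eqref{center}, $d\ge c\rho_k^K$ at that point.

If \eqref{lowerw} failed, there would be $y_i\to0$ and balls $B_i$ with $\bw(B_i)/s(y_i)^{m+2K}\to0$. A subsequence of the corresponding dilated pairs is a blow-up sequence. Its limit height measure vanishes on a ball, and is nonzero by \eqref{limitsup}. This contradicts Lemma~\ref{frequency}(1) and proves the claim.

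Let $\varrho$ be the distance from $0$ within $M$, and let $r$ be small. Suppose $\varrho(y)<r$ and $s=s(y)>0$. Since $s$ is much smaller than $|y|$, moving from $y$ toward $0$ we find in $B(y,s)$ a ball of radius $s/10$ on which $r-\varrho\ge s/10$. By \eqref{upperr} and \eqref{lowerw},
\[
\br(B(y,5s))\le C\int_{B(y,s)}(r-\varrho)_+^2\,d\bw\,.
\]
Vitali's covering lemma gives $\br(\{\varrho<r\})\le C\int(r-\varrho)_+^2\,d\bw$.

\emph{Step 5: conclusion.} By \eqref{Ek} and \eqref{centerbounds}, $\bH(0,r)=O(r^\infty)$. Lemma~\ref{frequency}(2) shows that $\bw=0$ near $0$. There $T$ is carried by $M$, so $T=p_\#T=g_0\curr M$. Thus $M$ is minimal near $0$, and smooth by Lemma~\ref{elliptic}.
\end{proof}

\section{Regularity of minimizers}

\subsection{Scales which are not flat}
For $x\in\spt(T)$ let $\bbeta(x,r)$ be the infimum, over $m$-planes $W$, of $r^{-1}\sup\{\dist(x'-x,W):x'\in\spt(T)\cap\B(x,r)\}$. Thus $\bh_\kappa(x,r)\le r\bbeta(x,r)$. Call $x$ \emph{$(\delta,r)$ pinched} if
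\[
\mu(\B(x,20r))\le(\Theta(x)+\delta)\,\balpha(m)(20r)^m\,.
\]

\begin{Lem}\label{splitting}
Given $\epsilon,\rho>0$ there is $\delta>0$ with the following property. If $T$ is admissible, $0\in\spt(T)$ is $(\delta,1)$ pinched and $\bbeta(0,1)\ge\epsilon$, then all $(\delta,1)$ pinched points of $\B(0,1)$ lie within distance $\rho$ of one $m_*$-plane.
\end{Lem}

\begin{proof}
Suppose the conclusion fails. Then there are pinched points $x_1,\dots,x_{m_*+1}\in\B(0,1)$, each at distance more than $\rho$ from the span of the preceding ones. Let $W$ be their span and $\pi_W$ the projection onto it. Applying \eqref{monotonicity} at $0$ and at the $x_i$ gives
\begin{equation}\label{almostcone}
\int_{\B(0,10)}\big(|S^\perp x|^2+\|S^\perp\pi_W\|^2\big)\,d\mu\le C(\rho)\delta\,.
\end{equation}
If $\dim W=m$, then $\dist(x,W)\le|S^\perp x|+C|x|\,\|S^\perp\pi_W\|$. So \eqref{meanvalue} gives $\bbeta(0,1)^2\le C(\rho)\delta$, which is impossible for small $\delta$.

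Let now $G=\Z$ and $\dim W=m-1$, and take counterexamples $T_k$ with $\delta_k\to0$. For each $j$, the set $\spt(T_k)\cap\B(0,9)$ has a $2^{-j}$ net whose size is bounded independently of $k$. List the $x_i$ and then these nets, and apply the Gram--Schmidt process. This embeds the closed span of $\spt(T_k)\cap\B(0,9)$ isometrically in $\ell_2$. Each $W_k$ becomes $W=\R^{m-1}$, and all supports lie in one compact set
\[
\{x:|x|\le9,\ \dist(x,\R^{n_j})\le2^{-j}\text{ for all }j\}\,.
\]
Minimality in $\B(0,9)$ is preserved, because orthogonal projections do not increase mass.

Along a subsequence $\mu_k\rightharpoonup\mu$. By the density bounds, the supports converge to $\spt(\mu)$ in $\oB(0,9)$, and $\mu$ obeys the same bounds. Test \eqref{stationary} with $\varphi x$ and with $\varphi e$, $e\in W$, and use \eqref{almostcone}. It follows that in $\oB(0,9)$ the measure $\mu$ is homogeneous and invariant under translations along $W$. So its support there is a union of half planes $P_i$ bounded by $W$. By the density bounds there are finitely many of them. They span a finite dimensional space $E$.

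Choose $r_k\in(6,7)$ so that the chains $T'_k=T_k\res\B(0,r_k)$ have bounded boundary mass. By the homotopy formula, the flat distance from $T'_k$ to $\pi_{E\#}T'_k$ tends to $0$. By the Federer--Fleming theorem in $E$, a subsequence of the $T'_k$ therefore converges in flat distance to an integral current $T_\infty$ in $E$. Lower semicontinuity of mass in $E$ gives $\|T_\infty\|\le\mu$. The usual cut and paste argument \cite[proof of Theorem 34.5]{Sim}, which needs only slicing, shows that $T_\infty$ is minimizing in $\oB(0,5)$ and that $\|T_\infty\|=\mu$ there.

By the constancy theorem $T_\infty=\sum q_i\curr{P_i}$ in $\oB(0,5)$, where $\partial\curr{P_i}=\curr W$, $q_i\ne0$ and $\sum q_i=0$. If $q_i>0>q_j$, then $\curr{P_i}-\curr{P_j}$ splits off $T_\infty$ with additive mass. It is thus minimizing, so $P_i$ and $P_j$ are opposite. Hence there are exactly two half planes and they form a plane. This contradicts the lower bound on $\bbeta(0,1)$ for the $T_k$.
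\end{proof}

\subsection{Decay or covering}
Fix $s>m_*$. A \emph{good cover} of a set $E\subset\B(0,1/100)$ is a finite cover by balls $\B(x_i,r_i/100)$ with $x_i\in E$, $r_i\le1/100$ and $\sum r_i^s\le1/2$. If $E$ lies within $\rho$ of an $m_*$-plane, a maximal $4\rho$ separated subset has at most $C\rho^{-m_*}$ points. We fix $\rho=\rho(s)$ so small that this gives a good cover with $r_i=400\rho$.

\begin{Lem}\label{dichotomy}
Given $\Lambda>1$ and $Q\in\{\|g\|:g\in G\}$, there are $0<\kappa\le\kappa_1$ and $\delta,\theta>0$ with the following property. Let $T$ be admissible. Let $E\subset\spt(T)\cap\B(0,1/100)$ contain $0$ and consist of $(\delta,1)$ pinched points of density $Q$. Then one of the following holds:
\begin{itemize}
\item[(a)] $\bh_\kappa(x,1/100)\le\Lambda^{-1}\bh_\kappa(0,1)$ for all $x\in E$;
\item[(b)] $E$ has a good cover with all $r_i\ge\theta$.
\end{itemize}
\end{Lem}

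\begin{proof}
Suppose not. For large $k$ take a counterexample $T_k,E_k$ with $\kappa=\theta=1/k$, and with $\delta\le1/k$ given by Lemma~\ref{splitting} for $\rho$ and $\epsilon=k^{-2}$. Since (b) fails, $h_k:=\bh_{1/k}(0,1)\le\bbeta(0,1)<k^{-2}$. Since (a) fails, $h_k>0$ by \eqref{hmonotone}.

A nearly optimal disk gives a $(2h_k,C/k)$ pair. By \eqref{massexcess2} and pinching, its multiplicity is $Q+o(1)$, hence equal to $Q$ for large $k$. Let $M'_k$ be the graph given by Lemma~\ref{centering}. After dilation by $4$, a subsequence of $(T_k,M_k')$ is a centered blow-up sequence with heights $Ch_k$.

The graph $M_k'$ satisfies $|Df'|+|D^2f'|\le3/k+Ch_k\le5/k$. By \eqref{restrict} and the failure of (a), some point of $\spt(T_k)\cap\B(0,1/50)$ is at distance more than $h_k/\Lambda$ from $M'_k$. So $\bw\ne0$ by \eqref{limitsup}, and Proposition~\ref{dimblowup} gives $\cH^s(\Delta)=0$. Cover $\Delta$ by finitely many open balls whose radii have a very small sum of $s$th powers. For large $k$ these contain the projection of the dilated set $E_k$, and $E_k$ lies within $o(1)$ of the base plane. Enlarging the balls by a fixed factor and centering them on $E_k$, we obtain (b), a contradiction.
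\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
By separability it suffices to work in the intersection of $\spt(T)$ with a small closed ball. We choose it so that this set is compact and all dilations of $T$ about its points by factors at least $1/r_0$ are admissible. Fix $s>m_*$. Call $x$ \emph{flat} if $\liminf_{r\to0}\bbeta(x,r)=0$.

\emph{Points which are not flat.} These are covered by countably many sets $E$ of the following kind. For some $\epsilon>0$ and $r_1\le r_0$, all $x\in E$ and $r\le r_1$ satisfy $\bbeta(x,r)\ge\epsilon$, and $x$ is $(\delta,r)$ pinched with $\delta$ as in Lemma~\ref{splitting}. Each $E\cap\B(x,r/100)$ then has a good cover after dilation. Iterating, we get $\cH^s(E)=0$.

\emph{Flat points.} At a flat point apply Lemma~\ref{basic} and \eqref{massexcess2}, with $M$ a plane, along a sequence of scales. This shows that the density belongs to the countable closed set $\{\|g\|:g\in G\}$. If the point $x$ is singular, then by Theorem~\ref{ucp} there is an integer $K$ such that
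\begin{equation}\label{finiteorder}
\bh_{\kappa_1}(x,r)\ge r^K\qquad\text{for arbitrarily small }r\,.
\end{equation}
So it suffices to prove that the set $\Sigma$ of points of a fixed density $Q$ which satisfy \eqref{finiteorder} with a fixed $K$ has $\cH^{s+\sigma K}(\Sigma)=0$ for every $\sigma>0$.

Let $n_0$ bound the size of the $10^{-4}r$ separated subsets of $\spt(T)\cap\B(x,r/100)$. Choose $\Lambda$ with $n_0\Lambda^{-\sigma}\le1/2$, and take $\kappa,\delta,\theta$ from Lemma~\ref{dichotomy}. The set $\Sigma$ is a countable union of sets $E$ whose points are $(\delta,r)$ pinched for all $r\le r_1$, for some $r_1\le r_0$. Fix such an $E$. A \emph{cell} is a pair $(x,r)$ with $x\in E$ and $r\le r_1$. It covers the set $E\cap\B(x,r/100)$ and has \emph{weight} $r^s\bh_\kappa(x,r)^\sigma$.

Apply Lemma~\ref{dichotomy} to the dilated cell. In case (a), replace the cell by at most $n_0$ cells of radius $r/100$. In case (b), replace it by the cells of the good cover and use \eqref{hmonotone}. In both cases the new cells cover the old set, their total weight is at most half the old weight, and their radii lie between $\theta'r$ and $r/100$, where $\theta'=\min\{\theta,1/100\}$. Start with finitely many cells covering $E$ and repeat indefinitely. The weights of all cells of all generations have a finite sum.

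Each $x\in E$ is covered by a sequence of cells $(x_j,r_j)$, each produced from the preceding one. Given a small $r$ as in \eqref{finiteorder}, take the last $j$ with $r_j/100\ge r$. Then $r\ge\theta'r_j/100$. By \eqref{hmonotone},
\[
\bh_\kappa(x_j,r_j)\ge\bh_\kappa(x,r)\ge\bh_{\kappa_1}(x,r)\ge(\theta'r_j/100)^K\,.
\]
So every point of $E$ is covered by infinitely many cells whose weight is at least a fixed multiple of the $(s+\sigma K)$th power of their radius. Hence $\cH^{s+\sigma K}(E)=0$. Letting $\sigma\to0$ and $s\to m_*$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere}]
Let $\hat T\in\cR_{m+1}(X;G)$ be the part of the cone over $T$ in $\{1/2\le|x|\le2\}$. Let $R$ be a cycle supported in a small ball about a point of $\spt(T)\cap V$. For almost every $\rho$, the slice of $R$ by $\{|x|=\rho\}$ is a cycle in a small ball of that sphere. So the corresponding slice of $\hat T+R$ has mass at least $\rho^m\bM(T)$. The slicing inequality \cite[\S2.3]{DZ} gives
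\[
\bM(\hat T+R)\ge\int_{1/2}^2\rho^m\bM(T)\,d\rho=\bM(\hat T)\,.
\]
Thus $\hat T$ is mass minimizing near that point, and its singular set there has dimension at most $m_*+1$. A smooth cone meets the spheres transversally, so the ray through a singular point of $T$ consists of singular points of $\hat T$. Eilenberg's inequality for the function $|x|$ gives $\dim_{\cH}\Sing(T)\le m_*$.
\end{proof}

\section{Examples}\label{sec.examples}

The two examples below show that the bounds in Theorem~\ref{main} cannot be lowered. In both we use that the product of a chain minimizing among all competitors with a cube is again minimizing, which follows by slicing.

\begin{Expl}[A branch point in infinite codimension]
Let $T\in\cR_2(X;\Z)$ be the image of $\{\zeta\in\mathbb C:|\zeta|\le1/2\}$ under $\zeta\mapsto(\zeta^2,\zeta^3,\zeta^4,\dots)$, where $X$ is complex $\ell_2$. Its projection to each $\mathbb C^n$ is a holomorphic curve, hence minimizing. Projections do not increase mass, and the masses of these projections converge to $\bM(T)$. So $T$ is minimizing. Its density is $2$ at the origin and $1$ at nearby points, so the origin is singular. No neighborhood of the origin in $\spt(T)$ lies in a finite dimensional subspace. The product of $T$ with $[0,1]^{m-2}$ has a singular set of dimension $m-2$.
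\end{Expl}

\begin{Expl}[A junction]
Let $G=\Z/3\Z$, with both nonzero elements of norm $1$. Let $T$ consist of three unit segments issuing from the origin at angles of $120$ degrees, each with coefficient $1$. The support of any chain with the same boundary connects the three end points, so $T$ is minimizing by the solution of Steiner's problem. The product of $T$ with $[0,1]^{m-1}$ has a singular set of dimension $m-1$.
\end{Expl}

\end{document}
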